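\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dom}{\mathrm{dom}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\WRTI}{\mathrm{regWRTI}}
\newcommand{\WRTL}{\mathrm{regWRTL}}

\begin{document}

\title[Learning and Backtracking without Restarts]{Learning and Backtracking without Restarts:\\ Pool Resolution Simulates Resolution on $k$-CNF Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that non-greedy clause learning does not need restarts on formulas of bounded width. More precisely, for every $k$, pool resolution and the system $\WRTI$ polynomially simulate general resolution on $k$-CNF formulas, with no added variable or clause. Earlier simulations either restart or modify the formula.

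First, in the language of Aschieri's analysis of backtracking games, we separate the position of a search from its state of knowledge, and we describe a refutation as a learning process that replays the search several times. Secondly, we show that a constant number of replays is enough. Last, we place these replays inside positions of a single search which are already lost. The simulation extends to wider formulas that contain enough disjoint short clauses. For arbitrary CNF formulas the question remains open.
\end{abstract}

\maketitle

\section{Introduction}

A clause learning algorithm assigns values to variables, meets a conflict, records a clause and backtracks. It may also \emph{restart}, that is, drop its whole assignment and keep its clauses. The aim of this paper is to determine whether restarts are needed to reach the full strength of resolution.

Two standard proof systems model the search without restarts. One is Van Gelder's \emph{pool resolution} \cite{VG}. The other is the system $\WRTI$ of Buss, Hoffmann and Johannsen \cite{BHJ}. Whether they polynomially simulate resolution has been asked ever since they were introduced (see \cite{BBJ,BK} and the survey \cite{BN}). We answer the question for all formulas of bounded width.

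\begin{theorem}[Simulation Theorem]\label{theorem-main}
For every $k$ there is a constant $c$ such that the following holds. If a $k$-CNF formula $F$ has a resolution refutation with $m\geq 2$ lines, then $F$ has a $\WRTI$ refutation and a pool resolution refutation of size at most $m^c$. Both can be computed from the given refutation in polynomial time.
\end{theorem}

Only the clauses of $F$ are required to be short. The given refutation may have any width and any depth. As far as we know, the statement is new for every $k\geq 3$.

\medskip

\textit{Clause learning with restarts.} Beame, Kautz and Sabharwal \cite{BKS} began the comparison of clause learning with resolution. Pipatsrisawat and Darwiche \cite{PD} proved that the usual algorithm, with suitable decisions and unlimited restarts, polynomially simulates resolution. Atserias, Fichte and Thurley \cite{AFT} obtained a related result for refutations of bounded width. In these simulations a restart is what lets the algorithm pass from one clause of the refutation to the next.

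\medskip

\textit{Simulations that modify the formula.} Hertel, Bacchus, Pitassi and Van Gelder \cite{HBPV} and Buss, Hoffmann and Johannsen \cite{BHJ} removed the restarts by adding new variables and clauses. Beame and Sabharwal \cite{BS} did so for a more realistic solver, and Buss and Yolcu \cite{BY} even for regular resolution. Regular resolution is exponentially weaker than resolution \cite{AJPU}, so a simulation of this kind cannot decide our question. These works are nevertheless the closest to ours. From \cite{BHJ,BS} we take the device of imitating restarts by a counter made of variables that the refutation does not use. Our task is to find such variables inside $F$.

\medskip

\textit{Upper bounds for particular formulas.} Formulas that are hard for regular resolution were the natural candidates for a separation. Bonet, Buss and Johannsen \cite{BBJ} gave short refutations without restarts for the guarded graph tautologies and for Urquhart's pebbling formulas. Buss and Ko{\l}odziejczyk \cite{BK} did the same for the stone formulas. Further formulas separating regular from general resolution are given in \cite{VEJN}. Each of the upper bounds exploits the structure of one family. Theorem \ref{theorem-main} rules out every candidate of bounded width.

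\medskip

\textit{Aschieri's states of knowledge.} Our terminology comes from classical Arithmetic. Building on the games of Coquand \cite{Coq} and of Berardi, Coquand and Hayashi \cite{BCH}, Aschieri \cite{Asc} lets a player compute with a finite \emph{state of knowledge}. Moves can be retracted, while the state only grows, and it grows in the plays that are lost. In his Chapter 4, strategies that backtrack are shown to be interchangeable with strategies that play from the beginning and enlarge their state after each defeat.

This parallels the relation between backtracking and restarting, and our proof has a similar shape. We first write a learning process that is free to replay, and we then convert it into a backtracking strategy that learns only in lost positions. The conversion itself has to be different from Aschieri's. His player may return to a position any number of times, whereas ours tries each value of a variable once and must keep within a polynomial bound.

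\medskip

\textit{What we do not prove.} Our refutations are \emph{non-greedy}: they go on branching after a clause has been falsified. This is permitted in $\WRTI$ and in pool resolution as defined in \cite{VG,HBPV}, with degenerate inferences. We claim nothing about greedy solvers, nor about the variant of pool resolution that forbids degenerate inferences. For unbounded width we obtain only Corollary \ref{corollary-wide}. The exponent $c$ grows very fast with $k$.

\medskip

\textit{Plan of the paper.} In \S\ref{section-trees} we recall the proof systems and restate them in terms of states of knowledge. In \S\ref{section-processes} we explain the idea of the proof and introduce learning processes. In \S\ref{section-bounding} we bound the number of replays by a constant. In \S\ref{section-simulation} we prove the Simulation Theorem and draw its consequences.

\section{Trees with Lemmas and States of Knowledge}\label{section-trees}

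\subsection{The Proof Systems}

A \emph{clause} is a finite set of literals with no complementary pair, and its \emph{width} is its cardinality. A \emph{formula} is a finite set of clauses. It is a $k$-CNF if all its clauses have width at most $k$. We write $\var(C)$ for the set of variables of $C$, and we call two clauses \emph{disjoint} if they share no variable. Logarithms are in base $2$.

An \emph{assignment} is a finite partial function from variables to $\{0,1\}$. Two assignments are \emph{compatible} if their union is an assignment. We write $\alpha[x\mapsto b]$ for the extension of $\alpha$ to a new variable $x$, and $\alpha\setminus\rho$ for the restriction of $\alpha$ to the variables outside $\dom\,\rho$. The least assignment that falsifies $C$ is $\alpha_C$. The formula $F|\rho$ results from $F$ by deleting the clauses satisfied by $\rho$ and the literals falsified by $\rho$. An object is \emph{over} a finite set $U$ if it mentions only variables of $U$.

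\begin{definition}[Decision Trees]
A \emph{decision tree} is a finite ordered binary tree whose inner nodes are labelled by variables, with no variable occurring twice on a branch. The two edges leaving an inner node are labelled $0$ and $1$, in either order. The \emph{position} of a node is the assignment read on the way to it from the root. The \emph{size} of the tree is its number of leaves. A \emph{complete tree on $Y$} is one whose leaves have as positions all the assignments with domain $Y$.
\end{definition}

\begin{definition}[$\WRTI$ and Pool Resolution \cite{BHJ,VG}]
A $\WRTI$ \emph{refutation} of $F$ is a decision tree with a clause at each node, such that:
\begin{enumerate}
\item The root has the empty clause.
\item Let a node have variable $x$, and let $C_0,C_1$ be the clauses of its children along the edges $0,1$. Then $\lnot x\notin C_0$, $x\notin C_1$, and the node has the clause $(C_0\setminus\{x\})\cup(C_1\setminus\{\lnot x\})$.
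\item Each leaf has either a clause of $F$ or a \emph{lemma}. A lemma is the clause of a node that comes earlier in post-order and is the root of an \emph{input} subtree, that is, of a subtree in which every inner node has a leaf as a child.
\end{enumerate}
Without the input condition one obtains $\WRTL$. \emph{Pool resolution} also omits the input condition, and uses the \emph{degenerate} rule in (2): the node has the resolvent if $x\in C_0$ and $\lnot x\in C_1$, and otherwise it has one of $C_0,C_1$ in which the variable $x$ does not occur.
\end{definition}

It is convenient to write a resolution refutation as a list of assignments.

\begin{definition}[Refutable Formulas]\label{definition-refutable}
A formula $F$ over $U$ is \emph{$m$-refutable} if it has at most $m$ clauses and there is a list of at most $m$ assignments over $U$, ending with $\emptyset$, in which each member $\alpha$ satisfies one of the following:
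\begin{enumerate}
\item[(a)] $\alpha$ falsifies a clause of $F$;
\item[(b)] $\alpha$ extends an earlier member;
\item[(c)] for some $x\notin\dom\,\alpha$, each of $\alpha[x\mapsto0]$ and $\alpha[x\mapsto1]$ extends an earlier member.
\end{enumerate}
\end{definition}

A resolution refutation with $m$ lines shows that the set of initial clauses it uses is $m$-refutable: replace each line $C$ by $\alpha_C$.

We denote by $F^x$ the result of Davis--Putnam elimination \cite{DP} of $x$. It consists of the clauses of $F$ in which $x$ does not occur, together with the non-tautological resolvents on $x$ of clauses of $F$. The next lemma is standard.

\begin{lemma}[Restriction and Elimination]\label{lemma-elimination}
Let $F$ be $m$-refutable over $U$.
\begin{enumerate}
\item $F|\rho$ is $m$-refutable over $U\setminus\dom\,\rho$.
\item $F^x$ is $m^2$-refutable over $U\setminus\{x\}$.
\end{enumerate}
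\end{lemma}

\begin{proof}
(1) Keep the members $\alpha$ that are compatible with $\rho$, and replace them by $\alpha\setminus\rho$. Every justification persists, except that (c) becomes (b) when its variable is in $\dom\,\rho$.

(2) Clearly $F^x$ has at most $m^2$ clauses. By (1), take lists $(\alpha_i)$ and $(\beta_j)$ for $F|\{x\mapsto0\}$ and $F|\{x\mapsto1\}$. List the unions $\alpha_i\cup\beta_j$ of compatible pairs, in the lexicographic order of $(i,j)$. The last one is $\emptyset$.

If $\alpha_i$ is justified by (b), so is the union. If $\alpha_i$ is justified by (c) with variable $y$, then the union is justified by (c) when $y\notin\dom\,\beta_j$, and by (b) otherwise. The same holds with the two lists exchanged. It remains to consider the case in which $\alpha_i[x\mapsto0]$ falsifies some $C\in F$ and $\beta_j[x\mapsto1]$ falsifies some $C'\in F$. If $x$ does not occur in one of $C,C'$, the union falsifies that clause. Otherwise it falsifies their resolvent.
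\end{proof}

\subsection{Backtracking Strategies}

What a search knows at a given moment is the set of positions it can already recognize as lost.

\begin{definition}[States of Knowledge, Steps]
We define:
\begin{enumerate}
\item A \emph{state} over $U$ is a set of assignments over $U$ which is closed under extension.
\item $S_F$ is the state of the assignments that falsify a clause of $F$.
\item $S|\rho$ is the state of the assignments $\alpha$ over $U\setminus\dom\,\rho$ such that $\alpha\cup\rho\in S$. Thus $S_F|\rho=S_{F|\rho}$.
\item A \emph{step} is a pair $(\alpha,x)$ with $x\notin\dom\,\alpha$. We call $x$ its \emph{pivot}. To \emph{execute} the step on $S$ is to add $\alpha$ and its extensions to $S$ if both $\alpha[x\mapsto0]$ and $\alpha[x\mapsto1]$ are in $S$, and to do nothing otherwise.
\end{enumerate}
\end{definition}

We shall use two immediate facts throughout. First, execution only enlarges a state, and it is monotone in the state. Secondly, let $(\alpha,x)$ be a step over $U\setminus\dom\,\rho$. Then executing the \emph{lifted} step $(\alpha\cup\rho,x)$ on $S$ has on $S|\rho$ exactly the effect of $(\alpha,x)$.

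\begin{definition}[Backtracking Strategies]
Let $S$ be a state over $U$. Consider a decision tree over $U$ in which some nodes with two leaf children carry a step $(\alpha,x)$, where $x$ is the variable of the node and $\alpha$ is contained in its position. Traverse the tree from left to right, starting with $S$ and executing each step after the two leaves below it have been visited.

The tree is a \emph{backtracking strategy from $S$} if the position of every leaf belongs to the state that is current when the leaf is visited. We write $\cost(S)$ for the least size of such a strategy, or $\infty$ if there is none.
\end{definition}

\begin{proposition}[Strategies into Refutations]\label{proposition-soundness}
A backtracking strategy from $S_F$ can be turned, in polynomial time, into a $\WRTI$ refutation and a pool resolution refutation of $F$ with the same underlying tree.
\end{proposition}

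\begin{proof}
We label the nodes in post-order. We maintain a set $G$ of clauses, initially $F$, such that the current state is contained in $S_G$. We also ensure that the clause of every node is falsified by its position.

Suppose a node carries a step $(\alpha,x)$, and both assignments $\alpha[x\mapsto b]$ are in the current state. Label its two leaves by clauses of $G$ falsified by these assignments. With either inference rule, the clause of the node is falsified by $\alpha$. The node is the root of an input subtree, so its clause may be used as a lemma, and we add it to $G$.

Label every other leaf by any clause of $G$ that its position falsifies. Label every other inner node according to the inference rule. The side conditions $\lnot x\notin C_0$ and $x\notin C_1$ hold because the clauses of the children are falsified by their positions. For the same reason the new clause is falsified by the position of the node. At the root the position is $\emptyset$, and so the clause is empty.
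\end{proof}

\begin{lemma}[Branching]\label{lemma-branching}
Let $S$ be a state over $U$ and $Y\subseteq U$. Then
\[\cost(S)\leq\sum_{\dom\,\beta=Y}\cost(S|\beta).\]
\end{lemma}

\begin{proof}
Below each leaf $\beta$ of a complete tree on $Y$, put a strategy from $S|\beta$ with its steps lifted by $\beta$. By monotonicity, what is learned below the earlier leaves does no harm.
\end{proof}

\section{Learning Processes}\label{section-processes}

\subsection{Idea of the Proof}

Once a position is lost, every leaf below it is lost too. A strategy can therefore go on branching there as it pleases, only in order to learn. We call such an excursion a \emph{round}. If we could replay from the empty position $m$ times, we would execute the given refutation one step per round. The difficulty is that a single search cannot replay.

Suppose now that a sequence of rounds never mentions a variable $y$. Then two consecutive rounds can be merged into one, by playing the first under $y=0$ and the second under $y=1$. So an unused variable halves the number of rounds. Moreover, a variable becomes unused once its value has been learned, because it can then be resolved out of $F$.

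Of course, learning a value costs rounds as well. Consider a clause $a\lor b$, and suppose that restrictions of $F$ can be refuted in $s$ rounds. Under $a=0$ the value of $b$ is known, so about $s/2$ rounds refute $a=0$. Now the value of $a$ is known, and about $s/2$ more rounds finish the refutation. Nothing has been gained.

A gain appears when we treat many disjoint clauses at once and choose a literal in each. The assignments that falsify many of these literals leave many shorter clauses, and they can all be treated in the same rounds. The other assignments must be treated one after the other. But they are few, and each of them comes with many known values. In this way a constant number of clauses halves the number of rounds, and $O(\log m)$ clauses bring it down to a constant $q$.

Finally, we remove $\log q+O(1)$ variables by Davis--Putnam elimination, at a polynomial cost. These variables merge the $q$ rounds into one and provide a lost position in which to play it.

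\subsection{Rounds and Their Basic Operations}

\begin{definition}[Rounds, Learning Processes]
We define:
\begin{enumerate}
\item A step $(\alpha,x)$ \emph{fits} a position $\beta$ if $\alpha$ is compatible with $\beta$ and $x\notin\dom\,\beta$.
\item A \emph{round} is a decision tree in which some leaves carry one step, which fits their position.
\item A \emph{learning process} $\Sigma$ is a finite sequence of rounds. Its \emph{length} is the number of rounds, and its \emph{size} is the sum of their sizes.
\item $\Sigma(S)$ is the state obtained from $S$ by executing the steps of $\Sigma$, round after round and from left to right. $\Sigma$ \emph{refutes} $F$ if $\emptyset\in\Sigma(S_F)$.
\end{enumerate}
\end{definition}

The leaves of a round need not be lost. By Definition \ref{definition-refutable}, an $m$-refutable formula is refuted by a process of length and size at most $m$, in which each round is a single leaf.

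The next lemma connects rounds with strategies.

\begin{lemma}[Learning in a Lost Position]\label{lemma-lost}
Let $S$ be a state over $U$, with $|U|\leq n$. Let $\gamma\in S$, and let $R$ be a round of size $z$ over $U\setminus\dom\,\gamma$. Then
\[\cost(S)\leq(n+2)z+\sum_{\beta}\cost(R(S)|\beta),\]
where $\beta$ ranges over the assignments other than $\gamma$ with the same domain as $\gamma$.
\end{lemma}

\begin{proof}
Take a complete tree on $\dom\,\gamma$ whose leftmost leaf is $\gamma$, and put the tree of $R$ below that leaf. Expand each leaf of $R$ that carries a step $(\alpha,x)$ as follows. Branch in turn on those variables of $\alpha$ which are still unassigned, ending in a leaf whenever the value disagrees with $\alpha$. Then branch on $x$, and attach the step to this last node.

The step fits its leaf and does not mention $\dom\,\gamma$. Hence no variable is repeated on a branch, and the position of the last node contains $\alpha$. We have produced at most $(n+2)z$ leaves. All of them extend $\gamma$, so they belong to $S$. After they have been visited, the state is $R(S)$. The other leaves of the complete tree are treated as in Lemma \ref{lemma-branching}.
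\end{proof}

We need three ways of building learning processes.

\begin{lemma}[Parallel Composition]\label{lemma-parallel}
Let $Y\subseteq U$ and $|Y|=d$. For some of the assignments $\beta$ with domain $Y$, let $\Sigma_\beta$ be a process over $U\setminus Y$ of length at most $s$ and size at most $z$. Then there is a process $\Sigma$ over $U$, of length at most $s$ and size at most $2^{d+1}z$, such that
\[\Sigma(S)|\beta\supseteq\Sigma_\beta(S|\beta)\]
for every state $S$ and each of these $\beta$.
\end{lemma}

\begin{proof}
The $i$-th round of $\Sigma$ is a complete tree on $Y$. Below the leaf $\beta$ we put the $i$-th round of $\Sigma_\beta$, when it exists, with its steps lifted by $\beta$. There are at most $z$ rounds, and each has at most $2^d$ leaves below which nothing was put.
\end{proof}

\begin{lemma}[Acceleration]\label{lemma-acceleration}
Let $Y\subseteq U$ and $|Y|=d$. Let $\Sigma$ be a process over $U\setminus Y$ of length $s$ and size $z$. Then some process over $U$, of length $\lceil s/2^d\rceil$ and size at most $z+2^d$, executes the same steps in the same order.
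\end{lemma}

\begin{proof}
Put $2^d$ consecutive rounds of $\Sigma$ below the leaves of a complete tree on $Y$, from left to right, and repeat. The steps still fit, since they do not mention $Y$.
\end{proof}

\begin{lemma}[Steps with a Common Pivot]\label{lemma-pivot}
Let $D$ be a set of variables with $2^{|D|}\geq2^wm$. Consider at most $m$ steps $(\alpha,x)$ with the same pivot $x\notin D$, where each $\alpha$ assigns at most $w$ variables of $D$. Then these steps can be placed, in some order, in a single round whose tree is a complete tree on $D$.
\end{lemma}

\begin{proof}
Each step fits at least $2^{|D|-w}\geq m$ leaves. So we can choose distinct leaves for the steps one at a time.
\end{proof}

\section{Bounding the Length of Learning Processes}\label{section-bounding}

Throughout this section we fix integers $m\geq2$ and $w\geq0$, and a set of variables $D$ with $2^{|D|}\geq2^wm$. It will be essential that the constants we obtain do not depend on $m$, $w$ or $D$.

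\begin{definition}[Admissible and Easy Formulas]
We define:
\begin{enumerate}
\item A formula $F$ over $U$ is \emph{admissible} if $D\subseteq U$, $F$ is $m$-refutable, and every clause of $F$ has at most $w$ variables in $D$.
\item Let $X\subseteq U\setminus D$ and $z\geq2^{|D|}$. An admissible $F$ is \emph{$(s,z)$-easy on $X$} if, for every assignment $\eta$ over $X$, the formula $F|\eta$ is refuted by a process over $U\setminus\dom\,\eta$ of length at most $s$ and size at most $z$.
\end{enumerate}
\end{definition}

By Lemma \ref{lemma-elimination}, admissibility is preserved by restrictions that assign no variable of $D$. If $F$ is $(s,z)$-easy on $X$ and $\rho$ is over $X$, then $F|\rho$ is $(s,z)$-easy on $X\setminus\dom\,\rho$.

We first show that every learned value halves the length of a process.

\begin{lemma}[Learned Values]\label{lemma-values}
Let $F$ over $U$ be $(s,z)$-easy on $X$, and let $\eta$ be an assignment with domain $\{y_1,\ldots,y_d\}\subseteq X$. There is a process $\Sigma$ over $U$, of length at most $s/2^d+d+1$ and size at most $(d+1)z+2^d$, with the following property. If $S\supseteq S_F$ contains the assignments $\{y_i\mapsto1-\eta(y_i)\}$ for $i=1,\ldots,d$, then $\emptyset\in\Sigma(S)$.
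\end{lemma}

\begin{proof}
Let $\eta_i$ be the restriction of $\eta$ to $\{y_1,\ldots,y_i\}$. We define $d$ rounds such that, after the $i$-th, the state contains $\alpha_C$ for every $C\in F|\eta_i$. This holds for $i=0$.

A clause $C\in F|\eta_i$ which is not in $F|\eta_{i-1}$ comes from a clause of $F|\eta_{i-1}$ by deleting a literal on $y_i$. Hence $\alpha_C[y_i\mapsto\eta(y_i)]$ is in the state after round $i-1$. So is $\alpha_C[y_i\mapsto1-\eta(y_i)]$, by the hypothesis on $S$. Therefore the step $(\alpha_C,y_i)$ adds $\alpha_C$. By Lemma \ref{lemma-pivot}, all these steps can be placed in one round of size $2^{|D|}\leq z$.

After these $d$ rounds the state contains $S_{F|\eta}$. Since $F$ is easy on $X$, the formula $F|\eta$ is refuted by a process of length at most $s$ and size at most $z$ that does not mention $y_1,\ldots,y_d$. We accelerate it with these variables, by Lemma \ref{lemma-acceleration}, and append it.
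\end{proof}

We come to the central lemma. The values needed by Lemma \ref{lemma-values} can be learned for less than they save.

\begin{lemma}[Speed-up Lemma]\label{lemma-speedup}
For all integers $j\geq0$ and $g\geq1$ there are positive integers $t=t(j,g)$ and $c=c(j,g)$, depending only on $j$ and $g$, such that the following holds. Let $F$ over $U$ be $(s,z)$-easy on $X$. Suppose that $F$ contains the empty clause, or contains $t$ pairwise disjoint clauses over $X$ of width at most $j$. Then $F$ is refuted by a process over $U$ of length at most $s/g+c$ and size at most $cz$.
\end{lemma}

\begin{proof}
By induction on $j$, for all $g$ simultaneously. A formula that contains the empty clause is refuted by the empty process. This settles the case $j=0$, with $t=c=1$.

Let $j\geq1$, and assume that $F$ does not contain the empty clause. Put $t'=t(j-1,2g)$ and $c'=c(j-1,2g)$. Choose $t\geq2$ so large that
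\begin{equation}\label{equation-t}
2g\cdot t^{t'}\leq2^{t-t'}.
\end{equation}
Pick one literal from each of the $t$ clauses, and let $Y=\{y_1,\ldots,y_t\}$ be the set of their variables. Call \emph{bad} the value of $y_i$ that falsifies the chosen literal, and \emph{good} the other value. For $I\subseteq\{1,\ldots,t\}$, let $\rho_I$ give the bad value to each $y_i$ with $i\in I$ and assign nothing else.

Our process starts from $S_F$ and has three parts. At the end, every $\rho_I$ will be in the state. This suffices, since $\rho_\emptyset=\emptyset$.

\smallskip
\emph{First part: many bad values, in parallel.} Let $\beta$ have domain $Y$ and at least $t'$ bad values. Each bad value shortens one of our clauses. So $F|\beta$ contains the empty clause, or contains $t'$ pairwise disjoint clauses over $X\setminus Y$ of width at most $j-1$. Moreover, $F|\beta$ is $(s,z)$-easy on $X\setminus Y$. By the induction hypothesis, it is refuted by a process over $U\setminus Y$ of length at most $s/(2g)+c'$ and size at most $c'z$.

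By Lemma \ref{lemma-parallel}, a single process of length at most $s/(2g)+c'$ and size at most $2^{t+1}c'z$ puts all these $\beta$ into the state.

\smallskip
\emph{Second part: forgetting the other variables.} Go through the assignments $\alpha$ with $\dom\,\alpha\subsetneq Y$ and at least $t'$ bad values, in order of decreasing $|\dom\,\alpha|$. For each of them use a one-leaf round with a step $(\alpha,y)$, where $y\in Y\setminus\dom\,\alpha$. Both extensions of $\alpha$ to $y$ are already in the state, so the step adds $\alpha$. This takes at most $3^t$ rounds. Afterwards $\rho_I$ is in the state whenever $|I|\geq t'$.

\smallskip
\emph{Third part: few bad values, in sequence.} Go through the sets $I$ with $|I|<t'$, in order of decreasing cardinality. There are at most $t^{t'}$ of them.

When the turn of $I$ comes, the current state $S$ contains $\rho_{I\cup\{i\}}$ for every $i\notin I$. Thus $S|\rho_I$ contains $S_{F|\rho_I}$ and, for every $i\notin I$, the assignment that just gives $y_i$ its bad value. Let $\eta$ give the good value to each $y_i$ with $i\notin I$. Apply Lemma \ref{lemma-values} to $F|\rho_I$ and $\eta$, with $d=t-|I|\geq t-t'$. Then lift the resulting process by $\rho_I$, using Lemma \ref{lemma-parallel}. We obtain a process that puts $\rho_I$ into the state. Its length is at most $s/2^{t-t'}+t+1$, and its size is at most $2^{t+1}((t+1)z+2^t)$.

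\smallskip
By (\ref{equation-t}), the total length is at most
\[\Bigl(\frac{s}{2g}+c'\Bigr)+3^t+t^{t'}\Bigl(\frac{s}{2^{t-t'}}+t+1\Bigr)\;\leq\;\frac{s}{g}+c'+3^t+t^{t'}(t+1).\]
The total size is at most $z$ times a number that depends only on $t$, $t'$ and $c'$. So a suitable $c$ exists.
\end{proof}

\begin{proposition}[Constantly Many Rounds]\label{proposition-constant}
For every $k$ there are integers $t$ and $q$, depending only on $k$, such that the following holds. Let $F$ over $U$ be admissible. Suppose that $F$ contains $t\lceil\log m\rceil$ pairwise disjoint clauses of width at most $k$ with no variable in $D$. Then $F$ is refuted by a process over $U$ of length at most $q$ and size at most $q^{\lceil\log m\rceil}2^{|D|}$.
\end{proposition}

\begin{proof}
Let $t=t(k,2)$ and $c=c(k,2)$. Put
\[s_i=m/2^i+2c,\qquad z_i=c^i2^{|D|}.\]
We show, by induction on $i$, that every admissible formula with $ti$ such clauses is refuted by a process of length at most $s_i$ and size at most $z_i$. For $i=0$, use one round for each step of the refutation.

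Suppose $F$ has $t(i+1)$ such clauses, and let $X$ be the set of variables of $t$ of them. For every $\eta$ over $X$, the formula $F|\eta$ is admissible and still contains the other $ti$ clauses. By the induction hypothesis, $F$ is $(s_i,z_i)$-easy on $X$. Lemma \ref{lemma-speedup} gives a process of length at most $s_i/2+c=s_{i+1}$ and size at most $cz_i=z_{i+1}$.

Finally, take $i=\lceil\log m\rceil$ and $q=2c+1$.
\end{proof}

\section{The Simulation Theorem}\label{section-simulation}

\subsection{Learning Processes into Backtracking Strategies}

We now remove the last $q$ replays. Eliminating variables makes clauses wider, and this is why we needed $q$ to be independent of $w$.

\begin{theorem}[Simulation from Disjoint Short Clauses]\label{theorem-disjoint}
For every $k$ there is an integer $c$ such that the following holds. Let $F$ be $m$-refutable over a set $U$ of at most $n$ variables, where $m\geq2$ and $n\geq1$, and let $v\geq1$ be an integer. Suppose that $F$ contains a family of at least $c(v+\log m)$ pairwise disjoint clauses of width at most $k$. Suppose also that every clause of $F$ has at most $v$ variables in the set $V$ of the variables of this family. Then
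\[\cost(S_F)\leq n(2^vm)^c.\]
\end{theorem}

\begin{proof}
We may assume that $F$ does not contain the empty clause. Take $t$ and $q$ from Proposition \ref{proposition-constant}, and put
\[d=\lceil\log q\rceil,\qquad e=k+d,\qquad w=2^ev,\qquad M=m^{2^e}.\]
From the given family we select the following clauses, all distinct:
\begin{enumerate}
\item one clause $A$;
\item $d$ clauses, from each of which we take one variable, forming a set $Y$;
\item $w+\lceil\log M\rceil$ clauses, from each of which we take one variable, forming a set $D$;
\item $e$ groups of $w+1$ clauses, which we call \emph{helpers};
\item $t\lceil\log M\rceil$ clauses, which we call \emph{reserves}.
\end{enumerate}
Since $d$, $e$ and $t$ depend only on $k$, there are enough clauses when $c$ is large. Note that $2^{|D|}\geq2^wM$.

Let $x_1,\ldots,x_p$, with $p\leq e$, enumerate $\var(A)\cup Y$. Define $F_0=F$ and $F_i=(F_{i-1})^{x_i}$. By Lemma \ref{lemma-elimination}, each $F_i$ is $M$-refutable over $U\setminus\{x_1,\ldots,x_i\}$. Each of its clauses has at most $2^iv\leq w$ variables in $V$. The reserves belong to every $F_i$.

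\smallskip
\emph{First stage: learning $F_p$.} We apply Lemma \ref{lemma-lost} once for each helper of the groups $1,\ldots,p$, in this order, and in every case left open by the previous application. A case is described by an assignment $\rho$ to the variables of the helpers used so far, and by a state $S\supseteq S_{F|\rho}$ over $U\setminus\dom\,\rho$. At the start, $\rho=\emptyset$ and $S=S_F$.

Let $B$ be the next helper, and let $i$ be its group. Consider the steps
\[(\alpha_C\setminus\rho,\;x_i),\]
where $C$ ranges over the clauses of $F_i\setminus F_{i-1}$ that are disjoint from $B$ and not satisfied by $\rho$. By Lemma \ref{lemma-pivot}, they can be placed in one round $R$ of size $2^{|D|}$. This round does not mention $\dom\,\rho$ or $\var(B)$. Moreover $\alpha_B\in S$, because $B\in F$ and $\rho$ assigns none of its variables. So Lemma \ref{lemma-lost} applies with $\gamma=\alpha_B$. It leaves fewer than $2^k$ cases $(\rho\cup\beta,\,R(S)|\beta)$.

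We claim that, in every case $(\rho,S)$ reached when group $i$ is finished, $S$ contains $S_{F_i|\rho}$. This is true for $i=0$. For $i\geq 1$, let $C\in F_i$ be a clause not satisfied by $\rho$. We must show that $\alpha_C\setminus\rho\in S$. If $C\in F_{i-1}$, this follows from the claim for $i-1$.

Otherwise $C$ is a resolvent on $x_i$ of two clauses of $F_{i-1}$. It has at most $w$ variables in $V$, so it is disjoint from one of the $w+1$ helpers of group $i$. Let $\rho'\subseteq\rho$ be the assignment at the moment when that helper was used. Both extensions of $\alpha_C\setminus\rho'$ to $x_i$ falsify a clause of $F_{i-1}|\rho'$. By the claim for $i-1$, they were in the state at that moment. Hence the step for $C$ added $\alpha_C\setminus\rho'$. Since $\alpha_C$ is compatible with $\rho$, the later restrictions give $\alpha_C\setminus\rho\in S$. This proves the claim.

\smallskip
\emph{Second stage: refuting $F_p$.} Let $(\rho,S)$ be a case reached when group $p$ is finished. Consider $F_p|\rho$ as a formula over
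\[U\setminus(\dom\,\rho\cup\var(A)\cup Y).\]
It is admissible for the parameters $M,w,D$, and it contains the reserves. By Proposition \ref{proposition-constant}, it is refuted by a process over the same set, of length at most $q\leq2^d$ and size at most $q^{\lceil\log M\rceil}2^{|D|}$.

Accelerating with $Y$, we obtain a single round $R$ that does not mention $\dom\,\rho$ or $\var(A)$. By the claim, $\emptyset\in R(S)$. Since $\alpha_A\in S$, we may apply Lemma \ref{lemma-lost} with $\gamma=\alpha_A$. Every state $R(S)|\beta$ contains $\emptyset$, and so has cost $1$.

\smallskip
\emph{Size.} The cases form a tree of depth at most $e(w+1)$, in which each node has fewer than $2^k$ children. So there are $2^{O(v)}$ cases. Each of them contributes at most
\[(n+2)\bigl(q^{\lceil\log M\rceil}2^{|D|}+2^d\bigr)+2^k\]
leaves, and $2^{|D|}\leq2^{w+1}M$. The total is $n(2^vm)^{O(1)}$, with constants that depend only on $k$.
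\end{proof}

A $k$-CNF either has many disjoint clauses or has a small set of variables that meets all its clauses. This familiar alternative completes the argument.

\begin{proof}[Proof of Theorem \ref{theorem-main}]
We show, by induction on $k$, that there is a $c_k$ such that
\[\cost(S_F)\leq n\,m^{c_k}\]
for every $m$-refutable $k$-CNF $F$ over at most $n$ variables, where $m\geq2$ and $n\geq1$. If $F$ contains the empty clause, the cost is $1$. This covers the case $k=0$.

Otherwise, let $c$ be given by Theorem \ref{theorem-disjoint}, and choose greedily a maximal family of pairwise disjoint clauses of $F$. If the family has at least $c(k+\log m)$ members, we apply that theorem with $v=k$.

If it has fewer, let $H$ be the set of its variables. Then $|H|\leq kc(k+\log m)$, and by maximality every clause of $F$ has a variable in $H$. So $F|\beta$ is an $m$-refutable $(k-1)$-CNF for every $\beta$ with domain $H$. By Lemma \ref{lemma-branching} and the induction hypothesis,
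\[\cost(S_F)\leq2^{|H|}\,n\,m^{c_{k-1}}\leq n\,m^{O(1)}.\]

Now let a resolution refutation with $m$ lines be given. Discard the initial clauses that it does not use. We are left with an $m$-refutable formula over at most $km$ variables, and Proposition \ref{proposition-soundness} yields the two refutations.

All the constructions are explicit. The recursion in Proposition \ref{proposition-constant} has logarithmic depth and constant branching. The states that occur are generated by polynomially many assignments. Hence the whole transformation takes polynomial time.
\end{proof}

\subsection{Consequences}

Every $\WRTI$ refutation is a $\WRTL$ refutation, and resolution polynomially simulates all the systems of \S\ref{section-trees}. Buss, Hoffmann and Johannsen \cite{BHJ} also proved that $\WRTI$ refutations are polynomially equivalent to the runs of their algorithm DLL-L-UP. This is a non-greedy search, with clause learning by unit propagation and with no restarts. We therefore obtain:

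\begin{corollary}[Restarts in Bounded Width]
For every fixed $k$, resolution, pool resolution, $\WRTL$, $\WRTI$ and non-greedy DLL-L-UP are polynomially equivalent on $k$-CNF formulas.
\end{corollary}

Long clauses are no obstacle when there are enough short ones.

\begin{corollary}[Formulas with Long Clauses]\label{corollary-wide}
For every $k\geq1$ there is a constant $c$ such that the following holds. Let $F$ be an $m$-refutable $W$-CNF over $n\geq1$ variables, with $m\geq2$. If $F$ contains at least $c(W+\log m)$ pairwise disjoint clauses of width at most $k$, then $F$ has $\WRTI$ and pool resolution refutations of size at most $n\,m^c$.
\end{corollary}

\begin{proof}
Let $c_0$ be the constant of Theorem \ref{theorem-disjoint}. Put $h=\lceil\log m\rceil$, $v=kh$ and $a=c_0(k+1)$. Let $P$ be the number of the given disjoint clauses. For large $c$ we have $P\geq ah$ and $P\geq2^{a+2}W$.

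Choose $ah$ of these clauses uniformly at random. A fixed clause of $F$ shares a variable with at most $W$ of the $P$ clauses. So the probability that it meets $h$ or more of the chosen ones is at most
\[\binom{ah}{h}\Bigl(\frac{W}{P}\Bigr)^h\leq\Bigl(\frac{2^aW}{P}\Bigr)^h\leq4^{-h}<\frac1m.\]
Hence, for some choice, every clause of $F$ has at most $v$ variables in the chosen clauses. Since $ah\geq c_0(v+\log m)$ and $2^v\leq(2m)^k$, Theorem \ref{theorem-disjoint} and Proposition \ref{proposition-soundness} give the result.
\end{proof}

\section{Conclusions and Further Work}

We have shown that, on formulas of bounded width, a single backtracking search can learn in polynomial size everything that resolution derives in polynomial size. The counter that earlier simulations add to the formula is obtained here from the formula itself, as its values are learned.

Two questions remain. The first concerns arbitrary CNF formulas. By Corollary \ref{corollary-wide}, a family that separates $\WRTI$ from resolution must have unbounded width and only few disjoint short clauses. Formulas all of whose clauses have logarithmic width are a natural test, since Lemma \ref{lemma-speedup} gives no polynomial bound for them. The second concerns greedy search. Our strategies do all their learning below positions that are already lost, and a greedy solver never goes there.

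\begin{thebibliography}{99}

\bibitem{AJPU} M. Alekhnovich, J. Johannsen, T. Pitassi, A. Urquhart, \emph{An exponential separation between regular and general resolution}, Theory of Computing 3 (2007).

\bibitem{Asc} F. Aschieri, \emph{Learning, Realizability and Games in Classical Arithmetic}, PhD thesis, Universit\`a di Torino and Queen Mary, University of London; arXiv, December 2010.

\bibitem{AFT} A. Atserias, J. K. Fichte, M. Thurley, \emph{Clause-learning algorithms with many restarts and bounded-width resolution}, Journal of Artificial Intelligence Research 40 (2011).

\bibitem{BKS} P. Beame, H. Kautz, A. Sabharwal, \emph{Towards understanding and harnessing the potential of clause learning}, Journal of Artificial Intelligence Research 22 (2004).

\bibitem{BS} P. Beame, A. Sabharwal, \emph{Non-restarting SAT solvers with simple preprocessing can efficiently simulate resolution}, Proceedings of AAAI 2014.

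\bibitem{BCH} S. Berardi, T. Coquand, S. Hayashi, \emph{Games with 1-backtracking}, Annals of Pure and Applied Logic 161 (2010).

\bibitem{BBJ} M. L. Bonet, S. Buss, J. Johannsen, \emph{Improved separations of regular resolution from clause learning proof systems}, Journal of Artificial Intelligence Research 49 (2014).

\bibitem{BHJ} S. Buss, J. Hoffmann, J. Johannsen, \emph{Resolution trees with lemmas: resolution refinements that characterize DLL algorithms with clause learning}, Logical Methods in Computer Science 4(4) (2008).

\bibitem{BK} S. Buss, L. A. Ko{\l}odziejczyk, \emph{Small stone in pool}, Logical Methods in Computer Science 10(2) (2014).

\bibitem{BN} S. Buss, J. Nordstr\"om, \emph{Proof complexity and SAT solving}, in Handbook of Satisfiability, second edition, IOS Press, 2021.

\bibitem{BY} S. Buss, E. Yolcu, \emph{Regular resolution effectively simulates resolution}, Information Processing Letters 186 (2024).

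\bibitem{Coq} T. Coquand, \emph{A semantics of evidence for classical arithmetic}, Journal of Symbolic Logic 60 (1995).

\bibitem{DP} M. Davis, H. Putnam, \emph{A computing procedure for quantification theory}, Journal of the ACM 7 (1960).

\bibitem{HBPV} P. Hertel, F. Bacchus, T. Pitassi, A. Van Gelder, \emph{Clause learning can effectively p-simulate general propositional resolution}, Proceedings of AAAI 2008.

\bibitem{PD} K. Pipatsrisawat, A. Darwiche, \emph{On the power of clause-learning SAT solvers as resolution engines}, Artificial Intelligence 175 (2011).

\bibitem{VG} A. Van Gelder, \emph{Pool resolution and its relation to regular resolution and DPLL with clause learning}, Proceedings of LPAR 2005, Lecture Notes in Computer Science 3835.

\bibitem{VEJN} M. Vinyals, J. Elffers, J. Johannsen, J. Nordstr\"om, \emph{Simplified and improved separations between regular and general resolution by lifting}, Proceedings of SAT 2020.

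\end{thebibliography}

\end{document}
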